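\documentclass[a4paper,11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Epi}{\mathrm{Epi}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}

\title{\sffamily\bfseries Optimal counterexamples to Malle's conjecture for fair counting functions}
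\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every number field and every group exponent, we find the optimal factor by which the naive version of Malle's conjecture for the product of ramified primes can underestimate the power of the logarithm in nilpotency class $2$. The main tool is an unconditional asymptotic formula with a power saving for all groups of class $2$.
\end{abstract}

\section{Introduction}
\subsection{Malle's conjecture}
A basic problem in arithmetic statistics is to count the extensions of a number field $k$ with Galois group $G$ and discriminant of norm at most $X$. Malle \cite{Malle} proposed an answer of the shape $cX^{1/a}(\log X)^b$, with $a$ and $b$ read off from the conjugacy classes of $G$. Kl\"uners \cite{Kluners} discovered that the proposed $b$ can be too small, because fields with a cyclotomic subfield may be unexpectedly numerous.

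\subsection{Fair counting functions}
Since the work of Wood \cite{Wood} on fair counting functions, it has become common to order fields by the norm $\ff(K/k)$ of the product of the ramified primes. To state Malle's prediction for this ordering, let $e$ be a multiple of the exponent of $G$ and put
\[
E := k(\mu_e), \qquad \Delta := \Gal(E/k) \subseteq (\Z/e\Z)^\ast.
\]
The group $G \times \Delta$ acts on $G$ by
\begin{equation}
\label{eAction}
(h, \alpha) \ast g := h g^{\alpha^{-1}} h^{-1}.
\end{equation}
Let $b(G, k) + 1$ be the number of orbits on $G - \{1\}$. It does not depend on $e$.

\begin{conjecture}[{\cite[Conjecture 1.2]{KP}}]
\label{cNaive}
For a non-trivial finite group $G$ and a number field $k$, there is $c > 0$ such that
\begin{equation}
\label{eNaive}
|\{K/k : \Gal(K/k) \cong G, \ \ff(K/k) \leq X\}| \sim c X (\log X)^{b(G, k)}.
\end{equation}
\end{conjecture}

Koymans and Pagano \cite[Theorem 1.3]{KP} disproved this folklore conjecture over $\Q$. Their groups have class $2$, exponent $9$ and order $3^{3n + 1}$ with $n \geq 2$. For each of them they count a subfamily of fields, whose logarithmic exponent is about $3b(G, \Q)$ for large $n$. This raises the questions of where counterexamples exist, how large the failure can be, and what the total count is.

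\subsection{Results}
Let $\mathcal{N}(e)$ be the collection of non-trivial finite groups of nilpotency class at most $2$ and exponent dividing $e$. Put $e' := e$ for odd $e$ and $e' := e/2$ for even $e$. Let $F$ be the largest subextension of $E/k$ whose Galois group is killed by $e'$, and set
\[
D(k, e) := [F : k] = [\Delta : \Delta^{e'}].
\]

\begin{theorem}
\label{tMain}
Let $k$ be a number field and let $e \geq 2$. For every $G \in \mathcal{N}(e)$, the asymptotic \eqref{eNaive} holds with some integer $b^\ast(G, k) \geq 0$ in place of $b(G, k)$. Moreover:
\begin{enumerate}
\item[(a)] We have
\[
\sup_{G \in \mathcal{N}(e)} \frac{b^\ast(G, k) + 1}{b(G, k) + 1} = D(k, e).
\]
\item[(b)] Conjecture \ref{cNaive} holds over $k$ for all $G \in \mathcal{N}(e)$ if and only if $\gcd(e', [k(\mu_e) : k]) = 1$.
\item[(c)] The smallest order of a counterexample of class at most $2$ over $\Q$ is $32$.
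\end{enumerate}
\end{theorem}

For any prime $\ell$ we have $D(k, \ell^j) \to \infty$ as $j \to \infty$. So over every number field there are $\ell$-groups of class $2$ for which the predicted exponent is wrong by an arbitrarily large factor. Since $D(\Q, 9) = 3$, the family in \cite{KP} turns out to be extremal for its exponent.

The upper bound in (a) requires counting the extensions for every group of class $2$. We do this with a power saving and for all counting functions. A \emph{counting function} on $\Hom(G_k, G)$ is a function
\[
\hh(\psi) = \prod_{v \in S} \hh_v(\psi|_{G_{k_v}}) \prod_{\pp \notin S} |\pp|^{a(g_\pp)}.
\]
Here $S$ is a finite set of places containing those dividing $e\infty$, the functions $\hh_v$ are positive and invariant under conjugation, $|\pp|$ is the norm, and $g_\pp$ generates the image of inertia at $\pp$. The real number $a(g)$ depends only on the conjugacy class of $\langle g \rangle$, and we require $a(1) = 0$ and $\min_{g \neq 1} a(g) = 1$. We put $G_{\min} := \{g : a(g) = 1\}$. The function $\ff$ is an example, and so is a suitable power of the discriminant in any faithful permutation representation.

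Let $\kappa: G_k \to \Delta$ be the cyclotomic character. For $\psi \in \Epi(G_k, G)$, let $W_\psi \subseteq G \times \Delta$ be the image of $(\psi, \kappa)$. We call the subgroups $W$ arising in this way \emph{realizable}, and we define
\[
N_W := \{g \in G : (g, 1) \in W\}, \qquad b_\hh(W) := |(N_W \cap G_{\min})/W|.
\]
Note that $N_W$ contains $G' := [G, G]$.

We call $(G, k)$ \emph{non-special} if, for each $m$ dividing the exponent of $G'$, an element of $k$ that is an $m$-th power in every completion is an $m$-th power in $k$. This always holds for $k = \Q$. By the Grunwald--Wang theorem \cite[Chapter X]{AT}, it also holds if $\sqrt{-1} \in k$ or if $G'$ has no element of order $8$.

\begin{theorem}
\label{tCount}
Let $k$ be a number field, let $G \in \mathcal{N}(e)$ and let $\hh$ be a counting function. There is $\delta > 0$ such that, for every realizable $W$,
\[
|\{\psi \in \Epi(G_k, G) : W_\psi = W, \ \hh(\psi) \leq X\}| = X P_W(\log X) + O(X^{1 - \delta}),
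\]
where $P_W$ is a polynomial with $\deg P_W \leq b_\hh(W) - 1$. At least one $P_W$ is non-zero. If $(G, k)$ is non-special, then $\deg P_W = b_\hh(W) - 1$ for every realizable $W$.
\end{theorem}

Here the zero polynomial has degree $-1$. We next describe the groups that approach the supremum. Write $H := \Gal(F/k)$ additively and put
\begin{equation}
\label{eGn}
B := \Z/e\Z \oplus H, \qquad G_n := B^n \rtimes H,
\end{equation}
where $h \in H$ acts on each copy of $B$ by $(x, y) \mapsto (x, y + xh)$.

\begin{theorem}
\label{tGn}
We have $G_n \in \mathcal{N}(e)$ and, as $n \to \infty$,
\[
b(G_n, k) \sim \frac{|B|^n}{D(k, e) \cdot |\Delta|}, \qquad b^\ast(G_n, k) \sim \frac{|B|^n}{|\Delta|}.
\]
If $n$ is large, then $100\%$ of the $G_n$-extensions of $k$, ordered by $\ff$, contain $F$.
\end{theorem}

We do not evaluate the leading constants, and we do not treat groups of class at least $3$. For special pairs $(G, k)$ we have only the stated upper bound for $\deg P_W$. This last restriction does not affect Theorems \ref{tMain} and \ref{tGn}.

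\subsection{Comparison with previous results and conjectures}
The groups \eqref{eGn} generalize those of \cite{KP}, which are the case $(k, e) = (\Q, 9)$. Further counterexamples to Conjecture \ref{cNaive} are due to Wang \cite{Wang}, including the nilpotent groups $C_{\ell^2} \wr C_\ell$ over $\Q$, and to Loughran--Santens \cite{LS}.

The exponents $b_\hh(W)$ are the ones predicted by the corrections of T\"urkelli \cite{Turkelli}, Koymans--Pagano, Wang and Loughran--Santens. Wang pointed out that one must restrict to realizable $W$. With $k = \Q$, $e = |G|$ and $\hh = \ff$, Theorem \ref{tCount} gives \cite[Conjecture 5.1]{KP}, with a power saving, for every non-empty family in class $2$. Our action \eqref{eAction} is normalized as in the proof of \cite[Proposition 5.4]{KP}.

The closest predecessor of Theorem \ref{tCount} is the work of Alberts--Bucur \cite[Section 1.6]{AB}. They obtain a power saving asymptotic for all groups of class $2$, assuming Lindel\"of-type bounds for Hecke $L$-functions, and they do not determine the degree of the polynomial. They also treat a number of groups unconditionally. For their example $16T11$ they show that the degree lies between $1$ and $3$, and Theorem \ref{tCount} shows that it is $3$. Abelian groups were handled by Wright \cite{Wright} and Wood \cite{Wood}.

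We take from \cite{AB} the idea of continuing a multiple Dirichlet series along abelian normal subgroups and then applying Bochner's tube theorem. We make two changes. We split the count according to $W$, which leaves at most a simple pole in each variable. We also replace the Lindel\"of hypothesis by a zero density estimate, in the spirit of \cite{PTW}. Our lower bound adapts the method of linked variables of Heath-Brown \cite{HB} and Fouvry--Kl\"uners \cite{FK}, applied to a parametrization by inertia elements as in \cite{KP}.

\subsection{Overview of the paper}
Section \ref{sConstruction} constructs many $G_n$-extensions containing $F$. Section \ref{sSeries} proves the asymptotic formula in Theorem \ref{tCount}, and Section \ref{sLower} finds the degree of $P_W$. In Section \ref{sOrbits} we count orbits and deduce Theorems \ref{tGn} and \ref{tMain}.

\section{The construction}
\label{sConstruction}
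Throughout, $G \in \mathcal{N}(e)$. We embed $\overline{k}$ in $\CC$ and put $\zeta_d := \exp(2\pi i/d)$. The number of prime factors of an ideal $\nn$ is $\omega(\nn)$. The letter $C$ denotes a constant, which may change from line to line.

For each prime $\pp \nmid e$ of $k$ we fix a prime $\PP$ of $\overline{k}$ above it and a Frobenius element $\Frob_\pp$ at $\PP$. We also fix an inertia element $\sigma_\pp$ at $\PP$ that generates tame inertia and multiplies the $e$-th roots of a uniformizer by $\zeta_e$. Evaluation at $(\sigma_\pp, \Frob_\pp)$ identifies $\Hom(G_{k_\pp}, G)$ with the set of pairs $(g, h)$ such that $hgh^{-1} = g^{|\pp|}$.

\begin{lemma}
\label{lGn}
The group $G_n$ lies in $\mathcal{N}(e)$, and \eqref{eAction} induces a faithful action of $H \times \Delta$ on $B$.
\end{lemma}

\begin{proof}
All commutators lie in the central subgroup $(0 \oplus H)^n$. For $h \in H$ and $(x, y) \in B$ we have
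\[
\sum_{j = 0}^{e - 1} (x, y + jxh) = \Big(ex, \ ey + \binom{e}{2}xh\Big) = 0,
\]
because $e' = \gcd(e, \binom{e}{2})$. So $G_n$ is killed by $e$. Finally, $(h, \alpha) \ast (1, 0) = \alpha^{-1}(1, h)$ equals $(1, 0)$ only if $\alpha = 1$ and $h = 0$.
\end{proof}

We will use Poisson summation for Galois cohomology, which is a form of Poitou--Tate duality; see \cite[Section 2]{AO}. Let $M$ be a finite $G_k$-module killed by $e$, and put $M^\vee := \Hom(M, \mu_e)$. Let $f_v: H^1(k_v, M) \to \CC$ be functions. Assume that almost all $f_\pp$ are invariant under $H^1_{\mathrm{ur}}(k_\pp, M)$ and equal to $1$ on it, and that their remaining values are absolutely summable over $\pp$. Then
\begin{equation}
\label{ePoisson}
\sum_{\xi \in H^1(k, M)} \prod_v f_v(\xi) = \frac{|H^0(k, M)|}{|H^0(k, M^\vee)|} \sum_{\chi \in H^1(k, M^\vee)} \prod_v \widehat{f}_v(\chi),
\end{equation}
where $\widehat{f}_v(\chi) := |H^0(k_v, M)|^{-1} \sum_{\xi \in H^1(k_v, M)} f_v(\xi) \langle \xi, \chi \rangle_v$ and $\langle \cdot, \cdot \rangle_v$ is the local Tate pairing.

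Write $M$ multiplicatively and put $\gamma \ast t := \gamma(t)^{\kappa(\gamma)^{-1}}$ for $\gamma \in G_k$ and $t \in M$. Suppose that $\pp \nmid e$, that $M$ is unramified at $\pp$, and that $f_\pp$ is invariant under $H^1_{\mathrm{ur}}$ and equal to $1$ on it. The map $\xi \mapsto t = \xi(\sigma_\pp)$ identifies $H^1/H^1_{\mathrm{ur}}$ with the set of $t$ satisfying $\Frob_\pp \ast t = t$. The function $\widehat{f}_\pp$ vanishes on ramified classes. For unramified $\chi$, and the appropriate sign convention for the pairing,
\begin{equation}
\label{eLocal}
\widehat{f}_\pp(\chi) = 1 + \sum_{\substack{t \in M - \{1\} \\ \Frob_\pp \ast t = t}} f_\pp(t) \cdot \chi(\Frob_\pp)(t).
\end{equation}

Now let $T$ be an abelian normal subgroup of $G$ and let $\psi_0 \in \Hom(G_k, G)$. Conjugation through $\psi_0$ makes $T$ a $G_k$-module. The homomorphisms congruent to $\psi_0$ modulo $T$ are the products $\xi\psi_0$ with $\xi$ a $1$-cocycle, and cohomologous cocycles give $T$-conjugate homomorphisms. The next lemma is a weak form of results of \cite{AO, DY}.

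\begin{lemma}
\label{lTwist}
Let $r(T)$ be the number of orbits of $G_k$ on $T \cap G_{\min}$ under $\ast$. As $s \downarrow 1$,
\[
\sum_{\psi \equiv \psi_0 \bmod T} \hh(\psi)^{-s} \asymp (s - 1)^{-r(T)}.
\]
This remains true if $\psi$ is required to be conjugate to $\psi_0$ at finitely many given places.
\end{lemma}

\begin{proof}
Enlarge $S$ by the given places, the primes ramified in $\psi_0$ and the primes of norm at most $|G|$. Apply \eqref{ePoisson} with $f_\pp(t) = |\pp|^{-a(t)s}$ for $\pp \notin S$. Only the finitely many $\chi$ unramified outside $S$ contribute. The factors \eqref{eLocal} are real, by the symmetry $t \mapsto t^{-1}$. They are positive, and they are largest for trivial $\chi$. For trivial $\chi$ their product is $\asymp (s - 1)^{-r(T)}$, by Chebotarev's theorem and Burnside's lemma.

Taking $f_v = 1$ for $v \in S$ gives the upper bound. For the lower bound, let $f_v$ be the indicator function of the trivial class for $v \in S$. Then $\widehat{f}_v$ is a positive constant, so we may discard all non-trivial $\chi$.
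\end{proof}

\begin{lemma}
\label{lSplit}
Let $\hh = \ff$ and suppose that $\psi_0$ is surjective modulo $T$. Then the sum of $\ff(\psi)^{-s}$ over the surjective $\psi \equiv \psi_0 \bmod T$ is $\asymp (s - 1)^{-r(T)}$.
\end{lemma}

\begin{proof}
A non-surjective $\psi$ has image in a proper subgroup $V$ with $VT = G$. Then $V \cap T$ is normal in $G$ and strictly smaller than $T$, so $r(V \cap T) < r(T)$. The $\psi$ with image in $V$ are all congruent modulo $V \cap T$. By Lemma \ref{lTwist} they contribute $o((s - 1)^{-r(T)})$.
\end{proof}

Lemma \ref{lSplit} applies to $G_n$, with $T = B^n$ and with $\psi_0$ the natural map $G_k \to H \subseteq G_n$.

\section{Continuing the generating series}
\label{sSeries}
Fix $S$ as above and an integer $n_0$. For an Artin representation $\tau$ of a field $K$ with $k \subseteq K \subseteq E$, let $\mm(\tau)$ be the product of the primes of $k$ outside $S$ above which $\tau$ ramifies. If the image of $\tau$ has order at most $n_0$, then its conductor has norm $\ll |\mm(\tau)|^C$.

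\begin{lemma}
\label{lZeros}
There are $\delta_0 \in (0, 1/4)$ and a set $\mathcal{E}$ of ideals of $k$, containing $(1)$, with the following properties.
\begin{itemize}
\item The set $\mathcal{E}$ has $O(Y^{1/4})$ elements of norm at most $Y$.
\item Suppose that $\tau$ is irreducible with nilpotent image of order at most $n_0$, and that $\mm(\tau) \notin \mathcal{E}$. Then $L(s, \tau) \neq 0$ for $\re s \geq 1 - \delta_0$ and $|\im s| \leq |\mm(\tau)|$.
\end{itemize}
\end{lemma}

\begin{proof}
Irreducible Artin representations with nilpotent image are cuspidal automorphic, by Arthur--Clozel \cite[Chapter 3, Theorem 7.1]{AC}. Consider the unitary cuspidal representations of $\mathrm{GL}_n$ over $K$ with normalized central character and analytic conductor at most $Q$. Thorner--Zaman \cite[Theorem 1.2]{TZ} prove that their $L$-functions have in total $O((QY)^{C(1 - \sigma)})$ zeros with $\re s \geq \sigma$ and $|\im s| \leq Y$, where the constants depend only on $n$ and $K$.

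Let $\mathcal{E}$ consist of $(1)$ and of the ideals $\mm(\tau)$ for which $L(s, \tau)$ has a zero in the stated region. Then $\mathcal{E}$ has $O(Y^{C\delta_0})$ elements of norm at most $Y$, and we take $\delta_0$ small.
\end{proof}

\begin{lemma}
\label{lBound}
Let $\rho$ be a non-trivial irreducible representation of $G_k$ such that $\rho(G_k)$ is supersolvable of order at most $n_0$ and $\rho(G_E)$ is nilpotent. Then $L(s, \rho)$ is entire. Put $q := |\mm(\rho)|$. For $0 < \epsilon < 1$, $0 < \delta \leq \delta_0/4$ and $\re s \geq 1 - \delta$ we have
\[
L(s, \rho) \ll_\epsilon (1 + |s|)^C \cdot
\begin{cases}
q^{C\delta + \epsilon} & \text{if } \mm(\rho) \in \mathcal{E}, \\
q^\epsilon & \text{if } \mm(\rho) \notin \mathcal{E},
\end{cases}
\]
where $C$ is independent of $\epsilon$ and $\delta$.
\end{lemma}

\begin{proof}
Supersolvable groups are monomial, so $L(s, \rho)$ is the $L$-function of a non-trivial Hecke character. Hence it is entire, and the first bound holds for all $\rho$ by convexity.

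Suppose that $\mm(\rho) \notin \mathcal{E}$, so that $q \geq 2$. The irreducible constituents $\tau$ of $\rho|_{G_E}$ are conjugate under $G_k$, so they all have $\mm(\tau) = \mm(\rho)$. In the identity
\[
L(s, \rho|_{G_E}) = \prod_{\theta \in \widehat{\Delta}} L(s, \rho \otimes \theta)
\]
every $\rho \otimes \theta$ is monomial, irreducible and non-trivial, so every factor is entire. Thus $L(s, \rho)$ has no zeros in the region of Lemma \ref{lZeros}.

Let $|t| \leq q/2$ and consider discs centered at $1 + \delta_0 + it$. We have $\log L(s, \rho) \ll 1$ on the disc of radius $\delta_0/2$. The Borel--Carath\'eodory theorem and convexity give $\log L(s, \rho) \ll \log q$ on the disc of radius $3\delta_0/2$. By the three circles theorem, $\log L(s, \rho) = o(\log q)$ on the disc of radius $5\delta_0/4$. This proves the second bound for $|\im s| \leq q/2$. For $|\im s| > q/2$ it follows from convexity after increasing $C$.
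\end{proof}

Fix a realizable $W$, write $N := N_W$, and let $\mathcal{C}$ be the set of $W$-orbits on $N - \{1\}$. If $(\psi, \kappa)$ takes values in $W$, then $\psi(\sigma_\pp) \in N$ for $\pp \notin S$. For $c \in \mathcal{C}$, let $\ff_c(\psi)$ be the product of $|\pp|$ over the $\pp \notin S$ with $\psi(\sigma_\pp) \in c$. We define
\[
Z(\mathbf{s}) := \sum_{\psi} \prod_{c \in \mathcal{C}} \ff_c(\psi)^{-s_c}, \qquad \Phi(\mathbf{s}) := Z(\mathbf{s}) \prod_{c \in \mathcal{C}} (s_c - 1).
\]
The sum is over the $\psi \in \Epi(G_k, G)$ with $W_\psi = W$ whose restriction at each $v \in S$ lies in a prescribed set, stable under conjugation.

\begin{theorem}
\label{tCont}
The series $Z(\mathbf{s})$ converges absolutely if $\re s_c > 1$ for all $c$. There is $\delta > 0$ such that $\Phi$ extends to a holomorphic function of polynomial growth on the region where $\re s_c > 1 - \delta$ for all $c$.
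\end{theorem}

\begin{proof}
For a fixed prime $\ell \mid e$, the groups $H^1(k, \Z/\ell\Z)$ and $H^1(k, \mu_\ell)$ have $O(\ell^{\omega(\nn)})$ classes unramified outside $S$ and $\nn$. By induction along a central series, there are $O(C^{\omega(\nn)})$ homomorphisms from $G_k$ to any given quotient of $G$ that are unramified outside $S$ and $\nn$. This gives absolute convergence. We may now assume that $\mathcal{C} \neq \varnothing$.

We claim that there is $\delta_1 > 0$ such that, for every $c \in \mathcal{C}$ and \emph{every} $\epsilon \in (0, 1/2)$, the function $\Phi$ extends holomorphically and with polynomial growth to
\[
\Omega_c := \{\mathbf{s} : \re s_c > 1 - \delta_1 \text{ and } \re s_{c'} > 1 + \epsilon \text{ for } c' \neq c\}.
\]
Let us first deduce the theorem. Take $\epsilon = \delta = \delta_1/(2|\mathcal{C}|)$. The union of the $\Omega_c$ is a connected tube, and its convex hull contains the region in the theorem. By Bochner's tube theorem \cite[Theorem 2.5.10]{Hormander}, every holomorphic function $f$ on the union extends to the hull. The extension takes no new value $y$, since otherwise $1/(f - y)$ would not extend. Applying this to the bounded function $\Phi(\mathbf{s})\prod_c (s_c + 1)^{-C}$ gives the theorem.

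We prove the claim in three steps.

\emph{Step 1: reduction to abelian cohomology.} Let $T \subseteq N$ be the subgroup generated by $c$. It is normal in $G$. It is abelian, because it lies in $\langle t \rangle G'$ for any $t \in c$. We identify $T$ with $T \times 1 \subseteq W$. M\"obius inversion on the lattice of subgroups of $W$ gives
\[
Z = \sum_{\substack{V \subseteq W \\ VT = W}} \mu(V, W) \sum_\pi Z_{V, \pi}.
\]
Here $\pi$ runs over the surjections $G_k \to W/T$ lifting $\kappa$. The series $Z_{V, \pi}$ is defined like $Z$, but with the sum running over all lifts $G_k \to V$ of $\pi$ that satisfy the conditions at $S$.

Fix $V$ and $\pi$ for which a lift $\Psi_0$ exists. Let $\nn$ be the product of the primes outside $S$ ramified in $\pi$. The group $M := V \cap T$ is normal in $W$, and it is a $G_k$-module through $\pi$. Up to a bounded constant factor, $Z_{V, \pi}$ is the left side of \eqref{ePoisson}, where $f_v(\xi)$ is the local weight of $\xi\Psi_0$.

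\emph{Step 2: the local factors.} Let $\mathbf{s} \in \Omega_c$. For $v \in S$ we have $\widehat{f}_v \ll 1$. For $\pp \mid \nn$, every local lift sends $\sigma_\pp$ outside $T$, so $\widehat{f}_\pp \ll |\pp|^{-1 - \epsilon}$.

At any other prime, $\pi$ has an unramified local lift to $V$, which we take to be $\Psi_0$ whenever $\Psi_0$ is unramified. Translating to this lift multiplies $\widehat{f}_\pp(\chi)$ by a root of unity independent of $\mathbf{s}$. After this translation, \eqref{eLocal} applies with $f_\pp(t) = |\pp|^{-s_{c'}}$ for $t \in c'$.

In particular, only those $\chi$ contribute that are unramified outside $S$ and $\nn$. Since $W$ is nilpotent, $M$ has a filtration whose quotients are trivial modules $\Z/\ell\Z$. So $M^\vee$ has a filtration with quotients $\mu_\ell$, and there are $O(C^{\omega(\nn)})$ such $\chi$.

If $M \neq T$, then $c$ is disjoint from $M$, and the product of the factors \eqref{eLocal} is holomorphic and bounded on $\Omega_c$. Suppose that $M = T$. Choose a cocycle representing $\chi$, and let $G_k$ act on the vector space with basis $(\mathbf{e}_t)_{t \in c}$ by
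\[
\rho(\gamma)\mathbf{e}_t := \chi(\gamma)(\gamma \ast t) \cdot \mathbf{e}_{\gamma \ast t}.
\]
This is a representation, by the cocycle relation and the identity $(\gamma x)(\gamma \ast t) = x(t)$ for $x \in M^\vee$. Formula \eqref{eLocal} becomes
\[
1 + \mathrm{tr}\,\rho(\Frob_\pp) |\pp|^{-s_c} + O(|\pp|^{-1 - \epsilon}).
\]
If $\delta_1 \leq 1/4$, the product of these factors is therefore $L(s_c, \rho)$ times a function that is holomorphic and $O_\epsilon(C^{\omega(\nn)})$ on $\Omega_c$.

\emph{Step 3: summing over $\pi$.} The group $G_k$ acts transitively on $c$, because $\pi$ is surjective. So $\rho$ is induced from a character and contains the trivial representation at most once. Moreover, $\rho$ factors through $M^\vee \rtimes W/T$. The filtration of $M^\vee$ shows that this group is supersolvable and that the image of $G_E$ in it is nilpotent. Hence Lemma \ref{lBound}, with $n_0 = |W|$, applies to each non-trivial constituent of $\rho$.

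Let $\delta_1 \leq \delta_0/4$. Then $(s_c - 1)Z_{V, \pi}$ is holomorphic on $\Omega_c$. Summing over all $\chi$ and all $\pi$ with a given $\nn$, and using $C^{\omega(\nn)} = |\nn|^{o(1)}$, we obtain
\[
\sum_\pi |(s_c - 1)Z_{V, \pi}(\mathbf{s})| \ll_\epsilon (1 + |s_c|)^C |\nn|^{-1 - \epsilon/2} \sum_{\mm \in \mathcal{E}, \ \mm \mid \nn} |\mm|^{C\delta_1},
\]
with $C$ independent of $\epsilon$ and $\delta_1$. The sum of the right side over $\nn$ is
\[
\ll_\epsilon (1 + |s_c|)^C \sum_{\mm \in \mathcal{E}} |\mm|^{C\delta_1 - 1}.
\]
By Lemma \ref{lZeros}, this converges if $C\delta_1 \leq 1/2$. That condition does not involve $\epsilon$, so the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tCount}, except for its last sentence]
Split the epimorphisms with $W_\psi = W$ according to the conjugacy classes of their restrictions at $S$. This writes $\sum_\psi \hh(\psi)^{-s}$ as a finite sum of terms $\lambda^{-s} Z((a(c)s)_c)$ with $\lambda > 0$. By Theorem \ref{tCont}, the series continues with polynomial growth in vertical strips to a half-plane $\re s > 1 - \delta$. If $\delta$ is small, its only possible singularity there is a pole at $s = 1$ of order at most $b_\hh(W)$.

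The coefficients are non-negative. If there is a pole of order $j \geq 1$, the Tauberian theorem \cite[Theorem A.1]{CLT} gives the asymptotic formula, with $\deg P_W = j - 1$ and a smaller $\delta$. If there is no pole, Landau's theorem gives it with $P_W = 0$.

By Shafarevich's theorem \cite[Theorem 9.6.1]{NSW} there is $\psi_0 \in \Epi(G_k, G)$. Choose finitely many primes whose Frobenius elements generate $G/G'$ under $\psi_0$. Since $G$ is nilpotent, any $\psi$ conjugate to $\psi_0$ at these primes is surjective. Apply Lemma \ref{lTwist} to the normal closure $T$ of an element of $G_{\min}$. It shows that the sum of $\hh(\psi)^{-s}$ over $\Epi(G_k, G)$ has a pole at $s = 1$. So some $P_W$ is non-zero.
\end{proof}

\section{Finding many extensions}
\label{sLower}
We keep $W$, $N$ and $\mathcal{C}$, and we put $b := |\mathcal{C}|$ and $\LL := (s - 1)^{-1}$ for real $s > 1$.

\begin{theorem}
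\label{tLower}
If $(G, k)$ is non-special, then $\sum_{W_\psi = W} \ff(\psi)^{-s} \gg \LL^b$ as $s \downarrow 1$.
\end{theorem}

We may assume that $b \geq 1$. Fix $\psi_0$ with $W_{\psi_0} = W$. A bar denotes reduction modulo $G'$, and we write $G/G'$ and its subgroup $A := N/G'$ additively. Let $e_0$ be the order of $\mu_e \cap k$.

Enlarge $S$ so that it contains the primes ramified in $\psi_0$ and those of norm at most $|G|$. Write $\mathcal{O}_S$ for the ring of $S$-integers and $k_S^\ast := \prod_{v \in S} k_v^\ast$. We also arrange that
\begin{itemize}
\item $\mathcal{O}_S$ is a principal ideal domain, and the images under $(\psi_0, \kappa)$ of the decomposition groups at $S$ generate $W$;
\item an $S$-unit that is a $2e$-th power in $k_S^\ast$ is an $e$-th power in $k$;
\item for $m$ dividing the exponent of $G'$, an $S$-unit that is an $m$-th power in $k_S^\ast$ is an $m$-th power in $k$.
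\end{itemize}
To see that this is possible, note that only finitely many classes in $k^\ast/k^{\ast m}$ have all valuations divisible by $m$. So for large $S$, an $S$-unit that is an $m$-th power in $k_S^\ast$ is an $m$-th power in every completion. The second point then follows from the Grunwald--Wang theorem, and the third from our hypothesis.

Put $U := k_S^\ast/k_S^{\ast 2e}$. For $\pp \notin S$, choose a generator $\varpi_\pp$ of $\pp\mathcal{O}_S$ whose image in $U$ lies in a fixed set of representatives for $U/\mathcal{O}_S^\ast$. By class field theory, this image depends only on the Frobenius of $\pp$ in a finite abelian extension $k_1/k$ unramified outside $S$. We enlarge $k_1$ so that $\overline{\psi}_0$ and $\kappa$ factor through $\Gal(k_1/k)$.

For a $\pp$-unit $x$ and $d_\pp := \gcd(e, |\pp| - 1)$, define $\ind_\pp(x) \in \Z/d_\pp\Z$ by
\[
x^{(|\pp| - 1)/d_\pp} \equiv \zeta_{d_\pp}^{\ind_\pp(x)} \bmod \PP.
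\]
The id\`ele class group of $k$ is $(k_S^\ast \times \prod_{\pp \notin S} \mathcal{O}_\pp^\ast)/\mathcal{O}_S^\ast$, which gives the following recipe for characters. Let $y_\pp$, for $\pp \notin S$, be elements of a finite abelian group $Y$, almost all zero, with $d_\pp y_\pp = 0$. Let $\xi_S: k_S^\ast \to Y$ be a homomorphism that agrees with $\sum_\pp \ind_\pp(\cdot) y_\pp$ on $\mathcal{O}_S^\ast$. Then there is $\xi: G_k \to Y$ with local components $\xi_S$ at $S$ such that, for all $\qq \notin S$,
\begin{equation}
\label{eCFT}
\xi(\sigma_\qq) = y_\qq, \qquad \xi(\Frob_\qq) \equiv \sum_{\pp \neq \qq} \ind_\pp(\varpi_\qq) y_\pp - \xi_S(\varpi_\qq) \bmod \langle y_\qq \rangle.
\end{equation}

For $g \in N$, let $A_g \subseteq A$ be the image of the centralizer of $g$ in $N$, and put $w(g) := [A : A_g]^{-1}$. For $\pp \notin S$ define
\[
R(g, \pp) := \{x \in A : hgh^{-1} = g^{|\pp|} \text{ for the } h \in G \text{ with } \overline{h} = \overline{\psi}_0(\Frob_\pp) + x\}.
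\]
This set depends only on $\langle g \rangle$ and on the Frobenius of $\pp$ in $k_1$. If it is non-empty, then it is a coset of $A_g$ and $d_\pp\overline{g} = 0$. In that case we pick a representative $x(g, \pp)$ depending on the same data.

A \emph{labelling} is a squarefree ideal $\nn$ coprime to $S$, together with elements $g_\pp \in N - \{1\}$ for $\pp \mid \nn$ such that $R(g_\pp, \pp) \neq \varnothing$. We call it \emph{good} if
\begin{align}
\sum_{\pp \mid \nn} \ind_\pp(\cdot)\overline{g}_\pp &= 0 \quad \text{in } \Hom(\mathcal{O}_S^\ast, A), \label{eGood1} \\
\sum_{\pp \mid \nn} \varpi_\pp \otimes \overline{g}_\pp &= 0 \quad \text{in } U \otimes A/e_0A, \label{eGood2} \\
\xi(\qq) := \sum_{\pp \mid \nn, \ \pp \neq \qq} \ind_\pp(\varpi_\qq)\overline{g}_\pp &\in R(g_\qq, \qq) \quad \text{for all } \qq \mid \nn. \label{eGood3}
\end{align}
We set $g_\pp := 1$ for $\pp \nmid \nn$.

\begin{lemma}
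\label{lLift}
For every good labelling there is $\psi \in \Epi(G_k, G)$ with $W_\psi = W$ and $\psi(\sigma_\pp) = g_\pp$ for all $\pp \notin S$.
\end{lemma}

\begin{proof}
By \eqref{eGood1}, we may apply \eqref{eCFT} with $y_\pp = \overline{g}_\pp$ and $\xi_S = 0$. The homomorphism $\overline{\psi}_0 + \xi$ lifts to $G$ locally everywhere. Indeed, at $S$ we use $\psi_0$, at the primes dividing $\nn$ we use \eqref{eGood3}, and at the other primes it is unramified. So the obstruction to a global lift is a locally trivial class in $H^2(k, G')$. By Poitou--Tate duality, the group of such classes is dual to the group of locally trivial classes in $H^1(k, (G')^\vee)$. The latter vanishes because $(G, k)$ is non-special. Hence a lift $\psi$ exists.

For $\pp \notin S$ put $z_\pp := \psi(\sigma_\pp)g_\pp^{-1} \in G'$. Both $\psi(\sigma_\pp)$ and $g_\pp$ satisfy the tame relation with $\psi(\Frob_\pp)$, so the order $m$ of $z_\pp$ divides $d_\pp$. By the choice of $S$, every homomorphism $\mathcal{O}_S^\ast \to \Z/m\Z$ extends to $k_S^\ast$. Thus \eqref{eCFT} gives a character $G_k \to \langle z_\pp \rangle$, unramified outside $S$ and $\pp$, that sends $\sigma_\pp$ to $z_\pp$. Dividing $\psi$ by these finitely many central characters, we obtain $\psi(\sigma_\pp) = g_\pp$ for all $\pp \notin S$.

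The image of $(\psi, \kappa)$ lies in $W$. It surjects onto $W/G'$, because $\xi$ is trivial at $S$. Since $G$ is nilpotent, $\psi$ is surjective. The commutator subgroup of the image is then $G' \times 1$, so the image is $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tLower}]
By Lemma \ref{lLift}, it suffices to show that the sum of $|\nn|^{-s}$ over good labellings is $\gg \LL^b$.

\emph{Step 1: expansion into characters.} Fix $g \in N - \{1\}$. The mean over $\pp$ of $w(g)\mathbf{1}_{R(g, \pp) \neq \varnothing} = |R(g, \pp)|/|A|$ is the proportion of elements of $W$ that fix $g$. These proportions are positive, and they add up to $b$ by Burnside's lemma. Therefore
\begin{equation}
\label{eModel}
\sum_{\text{labellings}} |\nn|^{-s} \prod_{\pp \mid \nn} w(g_\pp) = \prod_{\pp \notin S} \Big(1 + |\pp|^{-s} \sum_{g \neq 1, \ R(g, \pp) \neq \varnothing} w(g)\Big) \asymp \LL^b.
\end{equation}
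Call $\pp$ \emph{large} if $|\pp| > z := \exp(\LL^{1/2})$. Call a labelling \emph{rich} if, for each $g \in N - \{1\}$, the set $g^\Delta := \{g^\alpha : \alpha \in \Delta\}$ contains $g_\pp$ for some large $\pp$. Forbidding one value of $g$ at the large primes lowers the exponent in \eqref{eModel}. So the labellings that are not rich contribute $o(\LL^b)$ to \eqref{eModel}.

Let $\Sigma$ be the sum of $|\nn|^{-s}$ over the rich good labellings. We detect \eqref{eGood3} by characters $u_\pp: A/A_{g_\pp} \to \mu_e$ and find
\begin{equation}
\label{eExpand}
\Sigma = \sum_{\substack{\text{rich labellings} \\ \eqref{eGood1}, \ \eqref{eGood2}}} |\nn|^{-s} \sum_{(u_\pp)_{\pp \mid \nn}} \prod_{\pp \mid \nn} w(g_\pp) \, u_\pp\big(\xi(\pp) - x(g_\pp, \pp)\big).
\end{equation}
We call $\pp, \qq \mid \nn$ \emph{unlinked} if
\begin{equation}
\label{eUnlinked}
u_\qq(\overline{g}_\pp) = u_\pp(\overline{g}_\qq)^{-1} \in \mu_{e_0},
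\end{equation}
and \emph{linked} otherwise. A prime is unlinked with itself, since $\overline{g} \in A_g$. Write $\Sigma = \Sigma_0 + \Sigma_1$, where $\Sigma_1$ consists of the terms in which some large prime is linked with some prime dividing $\nn$.

\emph{Step 2: we have $\Sigma_0 \gg \LL^b$.} Let $\mathcal{B}$ be the group of bimultiplicative maps $\beta: A \times A \to \mu_{e_0}$ with $\beta(\overline{g}, A_g) = 1$ for all $g \in N$. These maps are alternating. We claim that, for a rich labelling, the tuples $(u_\pp)$ occurring in $\Sigma_0$ correspond bijectively to the $\beta \in \mathcal{B}$ through $u_\pp = \beta(\overline{g}_\pp, \cdot)$.

Every $\beta$ gives such a tuple. Conversely, the $\overline{g}_\pp$ with $\pp$ large generate $A$, and for a combination of them we set $\beta(\sum m_\pp\overline{g}_\pp, \cdot) := \prod u_\pp^{m_\pp}$. This is well defined, because its value at $\overline{g}_\qq$ is $u_\qq(\sum m_\pp\overline{g}_\pp)^{-1}$ by \eqref{eUnlinked}. The same equation shows that $\beta$ is skew-symmetric with values in $\mu_{e_0}$, and that $u_\qq = \beta(\overline{g}_\qq, \cdot)$ for all $\qq \mid \nn$. Richness then gives $\beta \in \mathcal{B}$, which proves the claim.

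By the power reciprocity law,
\[
\ind_\qq(\varpi_\pp) - \ind_\pp(\varpi_\qq) \equiv [\varpi_\pp, \varpi_\qq] \bmod e_0,
\]
where $[\cdot, \cdot]: U \times U \to \Z/e_0\Z$ is a skew-symmetric form given by the Hilbert symbols at $S$. The rule $\widetilde{\beta}(x \otimes y, x' \otimes y') := \beta(y, y')^{[x, x']}$ defines a symmetric bimultiplicative form on $U \otimes A/e_0A$. With $\lambda_\pp := \varpi_\pp \otimes \overline{g}_\pp$ we get
\[
\prod_{\pp \mid \nn} \beta(\overline{g}_\pp, \xi(\pp)) = \prod_{\{\pp, \qq\}} \widetilde{\beta}(\lambda_\pp, \lambda_\qq),
\]
where the second product is over unordered pairs of distinct primes dividing $\nn$.

Let $\mathcal{Q}$ be the finite abelian group of pairs $(\beta, Q)$, where $\beta \in \mathcal{B}$ and $Q: U \otimes A/e_0A \to \CC^\ast$ satisfies $Q(\lambda + \lambda') = Q(\lambda)Q(\lambda')\widetilde{\beta}(\lambda, \lambda')$. It surjects onto $\mathcal{B}$, since a symmetric $2$-cocycle with values in the divisible group $\CC^\ast$ is a coboundary. By \eqref{eGood2}, the last product equals $\prod_\pp Q(\lambda_\pp)^{-1}$. Define a character of $\mathcal{Q}$ by
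\[
\gamma_{g, \pp}(\beta, Q) := Q(\varpi_\pp \otimes \overline{g})^{-1} \beta(\overline{g}, x(g, \pp))^{-1}.
\]
Then the term of \eqref{eExpand} attached to $\beta$ has phase $\prod_\pp \gamma_{g_\pp, \pp}(\beta, Q)$, for any $Q$ above $\beta$. The sum of these phases over $\beta$ is $|\mathcal{B}|$ if $\prod_\pp \gamma_{g_\pp, \pp}$ is trivial, and $0$ otherwise. Now put
\[
\Lambda(g, \pp) := \big(\ind_\pp(\cdot)\overline{g}, \ \varpi_\pp \otimes \overline{g}, \ \gamma_{g, \pp}\big) \in \mathcal{Y} := \Hom(\mathcal{O}_S^\ast, A) \times (U \otimes A/e_0A) \times \widehat{\mathcal{Q}}.
\]
We have shown that $\Sigma_0/|\mathcal{B}|$ is the part of \eqref{eModel} coming from the rich labellings with $\sum_\pp \Lambda(g_\pp, \pp) = 0$. Dropping richness and using orthogonality gives
\[
\Sigma_0 = \frac{|\mathcal{B}|}{|\mathcal{Y}|} \sum_{\theta \in \widehat{\mathcal{Y}}} \ \prod_{\pp \notin S} \Big(1 + |\pp|^{-s} \sum_{g \neq 1, \ R(g, \pp) \neq \varnothing} w(g)\theta(\Lambda(g, \pp))\Big) + o(\LL^b).
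\]
For a pure tensor $\lambda$ we have $\widetilde{\beta}(\lambda, \lambda) = 1$, and so $Q(-\lambda) = Q(\lambda)^{-1}$. It follows that $\Lambda(g^{-1}, \pp) = -\Lambda(g, \pp)$. Hence every Euler factor is real, and it is positive because $|\pp| > |G|$. Keeping only the trivial $\theta$, we get $\Sigma_0 \gg \LL^b$ from \eqref{eModel}.

\emph{Step 3: reduction of $\Sigma_1$ to sums over primes.} List the large primes of $\nn$ as an ordered tuple $(\pp_1, \dots, \pp_r)$, with weight $1/r!$. Richness and \eqref{eUnlinked} depend only on the pairs $(g_\pp^\Delta, u_\pp)$, and not on the primes that carry them. Fix these pairs, and let $j$ be the first index such that $\pp := \pp_j$ is linked with some prime $\qq$. Fix also the primes of $\nn' := \nn/\pp$ and their labels. It remains to sum over $\pp$ and over $g_\pp = g^\alpha$ with $\alpha \in \Delta$, where $g$ and $u := u_\pp$ are fixed.

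Let $d$ be the order of $\overline{g}$ and put $K := k(\mu_d)$. Only primes $\pp$ that split completely in $K$ occur. We detect \eqref{eGood1} by characters. The factors depending on $(\pp, \alpha)$, apart from $|\pp|^{-s}$, are then of three kinds.
\begin{itemize}
\item The characters detecting \eqref{eGood1} and the $u_{\qq'}$ with $\qq' \mid \nn'$ together give a power residue symbol $(y/\alpha\PP_K)_d$, where $\PP_K := \PP \cap K$. Here $y$ is an $S$-unit times $\prod_{\qq' \mid \nn'} \varpi_{\qq'}^{m_{\qq'}}$, with $u_{\qq'}(\overline{g}) = \zeta_d^{m_{\qq'}}$.
\item There is the factor $u(\xi(\pp))$. By the choice of $S$, each character of $\mathcal{O}_S^\ast/\mathcal{O}_S^{\ast e}$ comes from a character of $U$. So by \eqref{eCFT}, this factor is $\nu(\Frob_\pp)$ times the value at $\varpi_\pp$ of a character of $U$. Here $\nu: G_k \to \mu_{2e}$ is unramified outside $S$ and $\nn'$, and $\nu(\sigma_\qq) = u(\overline{g}_\qq)$.
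\item The other factors, including the indicator functions of \eqref{eGood2} and of $R(g, \pp) \neq \varnothing$, are independent of $\alpha$. They depend only on the Frobenius of $\pp$ in $k_1$.
\end{itemize}
As $\alpha$ varies, $\alpha\PP_K$ runs uniformly over the primes of $K$ above $\pp$. After expanding in characters $\theta$ of $\Gal(k_1/k)$, our sum becomes a linear combination, with coefficients of bounded total size, of sums
\begin{equation}
\label{ePrimeSum}
\sum_{\mathfrak{r}} \tau(\Frob_{\mathfrak{r}}) |\mathfrak{r}|^{-s}, \qquad \tau(\sigma) := \frac{\sigma(y^{1/d})}{y^{1/d}} \nu(\sigma)\theta(\sigma) \quad (\sigma \in G_K).
\end{equation}
Here $\mathfrak{r}$ runs over the primes of $K$ of degree $1$ over $k$ with $|\mathfrak{r}| > z$ and $\mathfrak{r} \nmid \nn'$. The character $\tau$ has bounded order, and $\mm(\tau) \mid \nn'$. For $\gamma \in G_k$ we have
\[
\tau(\gamma\sigma_\qq\gamma^{-1}) = \gamma(u_\qq(\overline{g})) \cdot u(\overline{g}_\qq).
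\]
If this were $1$ for all $\gamma$, then \eqref{eUnlinked} would hold. So $\tau$ is non-trivial.

Let $\mathcal{S}(\nn')$ be the largest absolute value of \eqref{ePrimeSum} over all such $K$ and $\tau$. The weight $1/r!$ cancels the choices of $j$ and of an ordering of the other large primes. Thus, for a fixed $C_0$,
\begin{equation}
\label{eSigma1}
\Sigma_1 \ll \sum_{\nn' \text{ squarefree}} C_0^{\omega(\nn')} |\nn'|^{-s} \mathcal{S}(\nn').
\end{equation}

\emph{Step 4: we have $\Sigma_1 \ll 1$.} Without the factor $\mathcal{S}(\nn')$, the sum \eqref{eSigma1} is $O(\LL^{C_0})$. Trivially $\mathcal{S}(\nn') \ll \LL$. Take $\mathcal{E}$ from Lemma \ref{lZeros}, with $n_0$ a bound for the order of $\tau$, and put $J := 2C_0 + 10$.

By Rankin's trick, the $\nn'$ with $|\nn'| > \exp(\LL^2)$ contribute $O(\LL^{C_0 + 1}\exp(-\LL/2))$. The $\nn'$ divisible by some $\mm \in \mathcal{E}$ with $|\mm| > \LL^J$ contribute
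\[
\ll \LL^{C_0 + 1} \sum_{\mm \in \mathcal{E}, \ |\mm| > \LL^J} \frac{C_0^{\omega(\mm)}}{|\mm|} \ll \LL^{C_0 + 1 - J/2}.
\]
For the remaining $\nn'$ we claim that
\[
\sum_{|\mathfrak{r}| \leq x} \tau(\Frob_{\mathfrak{r}}) \log|\mathfrak{r}| \ll x\LL^{4 - J} \qquad (z \leq x \leq \exp(\LL^2)),
\]
where $\mathfrak{r}$ now runs over all primes of $K$ unramified in $\tau$. If $|\mm(\tau)| \leq \LL^J = (\log z)^{2J}$, this is the Siegel--Walfisz theorem for the fixed field $K$ \cite{Goldstein}. Otherwise $\mm(\tau) \notin \mathcal{E}$. Then Lemma \ref{lZeros} and the explicit formula, truncated at height $\LL^J$, bound the sum by $O(x^{1 - \delta_0}\LL^C + x\LL^{4 - J})$, which suffices.

The primes of higher degree, those dividing $\nn'$ and those of norm above $\exp(\LL^2)$ change \eqref{ePrimeSum} by less than any power of $1/\LL$. Partial summation therefore gives $\mathcal{S}(\nn') \ll \LL^{5 - J}$. Hence $\Sigma_1 \ll 1$ and $\Sigma \gg \LL^b$.
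\end{proof}

\begin{proof}[End of the proof of Theorem \ref{tCount}]
Take $Z$ with no conditions at $S$. Theorem \ref{tLower} says that $\Phi(1, \dots, 1) \neq 0$. We must show that $\Phi((a(c))_c) \neq 0$, for then the pole of $\sum_{W_\psi = W} \hh(\psi)^{-s}$ has order exactly $b_\hh(W)$.

Set $s_c = 1$ for all $c \subseteq G_{\min}$, and consider $\Phi(\mathbf{s})\prod_{c \not\subseteq G_{\min}} (s_c - 1)^{-1}$ as a function of the other real variables $s_c > 1$. It is a limit of positive multiples of $Z$, so it is non-negative and non-increasing in each variable. If it vanished at $(a(c))_c$, it would vanish on an open set, and hence everywhere. This would contradict $\Phi(1, \dots, 1) \neq 0$.
\end{proof}

\section{Counting orbits}
\label{sOrbits}
From now on $\hh = \ff$, and we write $b(W) := b_\ff(W)$. Each $G$-extension comes from $|\mathrm{Aut}(G)|$ epimorphisms. So Theorem \ref{tCount} shows that $b^\ast(G, k)$ exists, that $b^\ast(G, k) + 1$ is the order of the pole of $\sum_{\psi \in \Epi(G_k, G)} \ff(\psi)^{-s}$ at $s = 1$, and that
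\begin{equation}
\label{eMax}
b^\ast(G, k) + 1 \leq \max_{W \text{ realizable}} b(W),
\end{equation}
with equality for non-special pairs.

\begin{proposition}
\label{pUpper}
For $G \in \mathcal{N}(e)$ we have $b^\ast(G, k) + 1 \leq D(k, e)(b(G, k) + 1)$. If $(G, k)$ is non-special, then also $b^\ast(G, k) \geq b(G, k)$.
\end{proposition}

\begin{proof}
The identity $(xy)^e = x^ey^e[y, x]^{\binom{e}{2}}$ shows that commutators are killed by $e'$. Since $[y, x^{e'}] = [y, x]^{e'}$, the group $G/Z(G)$ is killed by $e'$ as well.

Let $W$ be realizable. The subgroup $W^+ := W \cdot (Z(G) \times 1)$ has the same orbits on $G$ as $W$. It is normal in $G \times \Delta$, because it contains $G' \times 1$. As $W$ surjects onto both factors, $(G \times \Delta)/W^+$ is a quotient both of $G/Z(G)$ and of $\Delta$. Its order is therefore at most $[\Delta : \Delta^{e'}] = D(k, e)$. So each orbit of $G \times \Delta$ splits into at most $D(k, e)$ orbits of $W$, and \eqref{eMax} gives the first assertion.

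For the second, it suffices to show that $G \times \Delta$ is realizable. Shafarevich's theorem for $G^j$ gives $j$ linearly disjoint $G$-extensions of $k$. If $2^j > |\Delta|$, one of them meets $E$ only in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tGn}]
Put $m := |B|$. In this proof the implied constants do not depend on $n$. By Lemma \ref{lGn}, a non-trivial element of $H \times \Delta$ fixes at most $(m/2)^n$ elements of $B^n$. By Burnside's lemma, the number of orbits of a subgroup $V \subseteq H \times \Delta$ on $B^n$ is
\begin{equation}
\label{eBurnside}
\frac{m^n}{|V|} + O((m/2)^n).
\end{equation}
An element of $G_n$ outside $B^n$ acts non-trivially on each copy of $B$, so it has at least $2^n$ conjugates. A realizable $W$ has index at most $|\Delta|$ in $G_n \times \Delta$. Hence both $G_n \times \Delta$ and $W$ have $O((m/2)^n)$ orbits outside $B^n$. Taking $V = H \times \Delta$ in \eqref{eBurnside} now gives the formula for $b(G_n, k)$.

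Let $\psi \in \Epi(G_k, G_n)$, and let $K$ be the $H$-extension cut out by $\psi$ modulo $B^n$. The image of $W_\psi$ in $H \times \Delta$ has order $[KE : k]$, so
\begin{equation}
\label{eGnUpper}
b(W_\psi) \leq \frac{m^n}{[KE : E] \cdot |\Delta|} + O((m/2)^n).
\end{equation}
In the other direction, apply Lemma \ref{lSplit} to the natural map $G_k \to H \subseteq G_n$. Here $G_k$ acts on $B^n$ through a subgroup of $H \times \Delta$ of order $|\Delta|$, because $F \subseteq E$. So $b^\ast(G_n, k) \geq m^n/|\Delta| + O((m/2)^n)$. Together with \eqref{eMax} and \eqref{eGnUpper}, this gives the formula for $b^\ast(G_n, k)$.

Finally, $F$ is the only $H$-extension of $k$ inside $E$. If $K \neq F$, then $[KE : E] \geq 2$, and \eqref{eGnUpper} gives $b(W_\psi) \leq b^\ast(G_n, k)$ for large $n$. By Theorem \ref{tCount}, such $\psi$ have density zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tMain}]
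Part (a) follows from Proposition \ref{pUpper} and Theorem \ref{tGn}.

For (b), note that $D(k, e) = 1$ if and only if $\gcd(e', |\Delta|) = 1$. If $D(k, e) > 1$, then (a) gives a counterexample. Suppose that $D(k, e) = 1$. If $8 \mid e$, then $|\Delta|$ is odd, and so $\sqrt{-1} \in k$. Thus $(G, k)$ is non-special for every $G \in \mathcal{N}(e)$, and Proposition \ref{pUpper} gives $b^\ast(G, k) = b(G, k)$.

For (c), first take $G = (\Z/4\Z)^2 \rtimes \Z/2\Z \in \mathcal{N}(4)$, with the action by inversion. It has $10$ conjugacy classes inside $T := (\Z/4\Z)^2$ and $4$ outside. All are stable under inversion, so $b(G, \Q) = 12$. Let $\psi_0: G_\Q \to \Z/2\Z \subseteq G$ cut out $\Q(\sqrt{-1})$. Then the action $\ast$ on $T$ is trivial, and Lemma \ref{lSplit} gives $b^\ast(G, \Q) \geq 14$.

Now let $G$ have class at most $2$ and order less than $32$. By \eqref{eMax} and Proposition \ref{pUpper}, it suffices to show that $b(W) \leq b(G, \Q) + 1$ for every realizable $W$. This is clear if $G$ is abelian or if $N := N_W$ equals $G$, so we exclude these cases. Then $|G| \in \{8, 16, 24, 27\}$, and $G/G'$ is non-cyclic of order $4$, $8$, $12$, $9$ respectively.

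The number of irreducible rational representations of $G$ is $b(G, \Q) + 2$. It exceeds the number of cyclic subgroups of $G/G'$, so
\[
b(G, \Q) + 1 \geq 4, \ 6, \ 8, \ 5
\]
in the four cases. On the other hand, $N$ is a proper subgroup, and complex conjugation fixes no element of order divisible by $3$. This gives $b(W) \leq 3, 7, 7, 4$ respectively.

Only the case $|G| = 16$ and $b(W) = 7$ remains. Then $|N| = 8$ and $W$ acts trivially on $N$, so $hgh^{-1} = g^\alpha$ for all $(h, \alpha) \in W$ and $g \in N$. In particular $N$ is abelian. Its exponent is not $8$, because $G/N$ has order $2$, and it is not $2$, because $G$ is non-abelian. So $N \cong \Z/4\Z \oplus \Z/2\Z$, and $G/N$ acts by inversion. The group $G \times \Delta$ therefore has $5$ orbits on $N - \{1\}$. The eight elements outside $N$ have order at most $4$ and two conjugates each, so they form at least $2$ further orbits. Hence $b(G, \Q) + 1 \geq 7$, as required.
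\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} B. Alberts and A. Bucur. Counting number fields using multiple Dirichlet series. arXiv:2602.23619.

\bibitem{AO} B. Alberts and E. O'Dorney. Harmonic analysis and statistics of the first Galois cohomology group. \emph{Res. Math. Sci.} 8 (2021), and corrigendum, \emph{ibid.} 10 (2023).

\bibitem{AC} J. Arthur and L. Clozel. \emph{Simple algebras, base change, and the advanced theory of the trace formula.} Ann. of Math. Stud. 120, Princeton University Press, 1989.

\bibitem{AT} E. Artin and J. Tate. \emph{Class field theory.} AMS Chelsea, 2009.

\bibitem{CLT} A. Chambert-Loir and Y. Tschinkel. Fonctions z\^eta des hauteurs des espaces fibr\'es. In \emph{Rational points on algebraic varieties}, Progr. Math. 199, Birkh\"auser, 2001, 71--115.

\bibitem{DY} R. Darda and T. Yasuda. Torsors for finite group schemes of bounded height. \emph{J. Lond. Math. Soc.} 108 (2023).

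\bibitem{FK} \'E. Fouvry and J. Kl\"uners. On the $4$-rank of class groups of quadratic number fields. \emph{Invent. Math.} 167 (2007), 455--513.

\bibitem{Goldstein} L. J. Goldstein. A generalization of the Siegel--Walfisz theorem. \emph{Trans. Amer. Math. Soc.} 149 (1970), 417--429.

\bibitem{HB} D. R. Heath-Brown. The size of Selmer groups for the congruent number problem, II. \emph{Invent. Math.} 118 (1994), 331--370.

\bibitem{Hormander} L. H\"ormander. \emph{An introduction to complex analysis in several variables.} Third edition, North-Holland, 1990.

\bibitem{Kluners} J. Kl\"uners. A counterexample to Malle's conjecture on the asymptotics of discriminants. \emph{C. R. Math. Acad. Sci. Paris} 340 (2005), 411--414.

\bibitem{KP} P. Koymans and C. Pagano. Malle's conjecture for fair counting functions. arXiv:2309.04838.

\bibitem{LS} D. Loughran and T. Santens. Malle's conjecture and Brauer groups of stacks. arXiv:2412.04196.

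\bibitem{Malle} G. Malle. On the distribution of Galois groups, II. \emph{Experiment. Math.} 13 (2004), 129--135.

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg. \emph{Cohomology of number fields.} Second edition, Springer, 2008.

\bibitem{PTW} L. B. Pierce, C. L. Turnage-Butterbaugh and M. M. Wood. An effective Chebotarev density theorem for families of number fields, with an application to $\ell$-torsion in class groups. \emph{Invent. Math.} 219 (2020), 701--778.

\bibitem{TZ} J. Thorner and A. Zaman. An unconditional $\mathrm{GL}_n$ large sieve. \emph{Adv. Math.} 378 (2021), 107529.

\bibitem{Turkelli} S. T\"urkelli. Connected components of Hurwitz schemes and Malle's conjecture. \emph{J. Number Theory} 155 (2015), 163--201.

\bibitem{Wang} J. Wang. Counterexamples for T\"urkelli's modification on Malle's conjecture. arXiv:2502.04261.

\bibitem{Wood} M. M. Wood. On the probabilities of local behaviors in abelian field extensions. \emph{Compos. Math.} 146 (2010), 102--128.

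\bibitem{Wright} D. J. Wright. Distribution of discriminants of abelian extensions. \emph{Proc. London Math. Soc.} 58 (1989), 17--50.
\end{thebibliography}

\end{document}
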